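\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}[1]{\overline{M}_{0,#1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{On the strong rigidity of moduli of pointed rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10; Secondary 14C17, 14E30, 32Q55}
\keywords{Moduli of curves, strong rigidity, K\"ahler manifolds, cohomology rings}

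\begin{abstract}
Let $\M{n}$ be the moduli space of stable $n$-pointed rational curves, with $n\geq 6$. We study to what extent its topology determines its complex structure. We show that a compact K\"ahler manifold with the integral cohomology ring and the first Chern class of $\M{n}$ is isomorphic to $\M{n}$. In particular, $\M{n}$ is the only K\"ahler manifold in its deformation class. If $n$ is even, we prove that every compact K\"ahler manifold homeomorphic to $\M{n}$ is isomorphic to it. Both results rest on a superrigidity theorem: up to rescaling, every non-degenerate homomorphism from the cohomology ring of $\M{n}$ to the numerical Chow ring of a smooth projective variety $X$ is induced by a unique morphism $X\rightarrow\M{n}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
In \cite{Hac} P. Hacking proved that in characteristic zero the stack $\overline{\mathcal{M}}_{g,n}$ has no infinitesimal deformations, as M. Kapranov had predicted. B. Fantechi and A. Massarenti extended this to $\M{n}$ over any field in \cite{FM1}, and to Hassett's moduli of weighted curves in \cite{FM2}. Non-commutative deformations were studied by S. Okawa and T. Sano in \cite{OS}.

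These results only concern complex structures close to the given one. On the other hand, the heuristic offered in \cite{Hac} comes from Mostow rigidity, where the topology determines the geometry. The aim of this paper is to prove theorems of this stronger kind for $\M{n}$.

Since $\M{n}$ is simply connected, the harmonic map method of Y.-T. Siu \cite{Siu} does not apply. The classical theorems in the simply connected case are those of F. Hirzebruch and K. Kodaira \cite{HK} for $\PP^d$, and of E. Brieskorn \cite{Br} for quadrics: in odd dimension these varieties are determined among K\"ahler manifolds by their topology. Projective spaces of even dimension were settled by S.-T. Yau \cite{Yau}. These proofs use that the second Betti number is one, whereas that of $\M{n}$ grows exponentially with $n$. The following statement collects Theorems \ref{chern} and \ref{pont}.

\begin{theoremn}\label{thm1}
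Let $X$ be a compact K\"ahler manifold and $n\geq 6$. Then $X$ is biholomorphic to $\M{n}$ in each of the following cases:
\begin{itemize}
\item[(i)] there is an isomorphism of graded rings $H^*(\M{n},\ZZ)\cong H^*(X,\ZZ)$ preserving the first Chern class;
\item[(ii)] $n$ is even, and $X$ is homeomorphic to $\M{n}$.
\end{itemize}
In particular, for any $n\geq 6$ a compact K\"ahler manifold which is deformation equivalent or symplectomorphic to $\M{n}$ is biholomorphic to $\M{n}$.
\end{theoremn}

For manifolds which are not uniruled, rigidity under K\"ahler deformations in the large follows from local rigidity, see \cite{MM} and \cite{Li}. This is false for rational varieties. Indeed, the last assertion of Theorem \ref{thm1} fails for $\M{5}$ and for some Hassett spaces, see Remark \ref{sharp}. The parity condition in (ii) says that $\M{n}$ has odd dimension, as in \cite{HK} and \cite{Br}. For odd $n$ we prove that $X$ is a finite cover of $\M{n}$, but we leave open whether this cover is always trivial.

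The main step is to produce a morphism $X\rightarrow\M{n}$ from cohomological data alone. We denote by $N^*(X)$ the ring of cycles with real coefficients modulo numerical equivalence. In Theorem \ref{super} we prove a slightly stronger form of the following result.

\begin{theoremn}\label{thm2}
Let $X$ be a smooth complex projective variety, $n\geq 6$, and let
$$\phi:H^{2*}(\M{n},\RR)\rightarrow N^*(X)$$
be an injective homomorphism of graded $\RR$-algebras. Then there are a unique morphism $f:X\rightarrow\M{n}$ and a unique $c\in\RR^*$ such that $\phi=c^jf^*$ on $H^{2j}$ for every $j$.
\end{theoremn}

No positivity or integrality is assumed on $\phi$. One may regard Theorem \ref{thm2} as a Castelnuovo--de Franchis theorem with a simply connected target. A related statement for Chow rings of matroids is \cite[Theorem 5.12]{AHK}, where the morphism is part of the hypothesis.

In Section \ref{Sprel} we recall the results we need. In Section \ref{Ssuper} we prove Theorem \ref{thm2}: we show that the images of the cross-ratio classes are nef, then that they define fibrations over curves, and finally that these fibrations come from a configuration of points on $\PP^1$. In Section \ref{Sstrong} we deduce Theorem \ref{thm1} by means of Mori theory and a vanishing theorem. The proof of (ii) is an induction whose first case relies on the Segre cubic.

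\section{Preliminaries on moduli of pointed rational curves}\label{Sprel}
We work over $\CC$. We set $d=n-3$, and $R_n=H^{2*}(\M{n},\RR)$, graded so that divisors have degree one. The boundary divisors are denoted by $D_I=D_{I^c}$, where $I\subset\{1,\dots,n\}$ and $2\leq |I|\leq n-2$.

For a set $T$ of at least four markings let $\pi_T:\M{n}\rightarrow\M{T}$ be the forgetful morphism, and $x_T=\pi_T^*[pt]$. \textit{The letters $S$ and $P$ always denote sets of four and five markings respectively.} We say that $I$ \textit{splits} $S$ if $|I\cap S|=2$. A \textit{cross-ratio} of $S$ is the composition of $\pi_S$ with an isomorphism $\M{S}\cong\PP^1$ taking the boundary to $\{0,1,\infty\}$. We will use the following standard facts, see \cite{Ke}, \cite{KM}, \cite{GHP}.
\begin{itemize}
\item[-] The ring $H^*(\M{n},\ZZ)$ is torsion free and generated by the $D_I$. For any ordering $i,j,k,l$ of $S$ we have
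\begin{equation}\label{keel}
x_S=\sum_{i,j\in I,\ k,l\notin I}D_I.
\end{equation}
If $I$ and $J$ split some $S$ in different ways then $D_ID_J=0$. We have $x_S^2=0$, and $x_SD_I=0$ if and only if $I$ splits $S$.
\item[-] $D_I\cong\M{|I|+1}\times\M{|I^c|+1}$, and its normal bundle is minus the sum of the two $\psi$-classes at the node. The restriction $H^*(\M{n},\ZZ)\rightarrow H^*(D_I,\ZZ)$ is surjective.
\item[-] $\M{P}$ is the quintic del Pezzo surface. The five classes $x_S$ with $S\subset P$ are a basis of $\pi_P^*H^2(\M{P},\RR)$, and the product of two distinct ones is $x_P$.
\item[-] The product of the $\pi_S$ is a closed embedding $\M{n}\rightarrow\prod_S\M{S}$.
\item[-] If $\sum a_i=d$ then $\psi_1^{a_1}\cdots\psi_n^{a_n}=\binom{d}{a_1,\dots,a_n}$.
\end{itemize}
Let $B_j$ be the sum of the distinct divisors $D_I$ with $|I|=j$. The canonical class of $\M{n}$ is
\begin{equation}\label{can}
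K_0=\sum_i\psi_i-2\sum_{2\leq j\leq n/2}B_j=\sum_{2\leq j\leq n/2}\Big(\frac{j(n-j)}{n-1}-2\Big)B_j.
\end{equation}

The one-dimensional boundary strata are called \textit{F-curves}. The class of an F-curve $F$ is given by a partition of the markings into four parts. By \cite[Lemma 4.3]{KM} the number $D_IF$ is $1$ if $I$ is the union of two parts, $-1$ if $I$ or $I^c$ is a part, and $0$ otherwise. Furthermore $K_0F=2-l$, where $l$ is the number of parts with one element.

If $|I|=3$ we denote by $F_I$ the class of a fiber of $D_I\cong\PP^1\times\M{n-2}\rightarrow\M{n-2}$. It is the class of an F-curve, and $K_0F_I=D_IF_I=-1$.

\begin{Theorem}[{\cite[Theorems 1.2, 1.3]{KM}}]\label{KM}
The classes $B_j$ are linearly independent and generate the cone of $S_n$-invariant effective classes. A non-zero invariant nef class is big. The cone of curves of $\M{6}$ is generated by F-curves.
\end{Theorem}

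\subsection{Some notions of positivity}
Let $X$ be a smooth projective variety of dimension $m\geq 2$. For $A\in N^1(X)$ we set $q_A(u,v)=uvA^{m-2}$. By the Hodge index theorem $q_A$ has signature $(1,\rho-1)$ on $N^1(X)$ if $A$ is ample, and so it has at most one positive eigenvalue if $A$ is nef. We apply the Hodge index theorem to singular surfaces by passing to a resolution.

Let $q$ be a symmetric form with exactly one positive eigenvalue, and $q(e,e)>0$. If $q(u,u)$, $q(v,v)$, $q(u,e)$, $q(v,e)$ are non-negative, then the Cauchy--Schwarz inequality on $e^{\perp}$ gives
\begin{equation}\label{KT}
\sqrt{q(u,u)q(v,v)}\leq q(u,v)\leq \frac{2\,q(u,e)\,q(v,e)}{q(e,e)}.
\end{equation}
These are the Khovanskii--Teissier inequality and its reverse, see \cite{HX2}.

We call a curve class \textit{movable} if it is non-negative on all effective divisors. A non-zero movable class is positive on big classes. We will use Siu's criterion \cite[Theorem 2.2.15]{La}: if $N,N'$ are nef and $N^m>mN^{m-1}N'$ then $N-N'$ is big. Finally, we need the following three theorems.

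\begin{Theorem}[{\cite[Theorem A, Sections 2, 3]{BFJ}}]\label{BFJ}
The volume is of class $C^1$ on the big cone, and its differential at $D$ is the curve class $m\langle D^{m-1}\rangle$. There are smooth birational models $\mu_j:X_j\rightarrow X$ and nef classes $N_j$ on $X_j$, with $\mu_j^*D-N_j$ pseudo-effective, such that $N_j^m\rightarrow\vol(D)$ and $\mu_{j*}N_j^{m-1}\rightarrow\langle D^{m-1}\rangle$.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 2.1]{To}}]\label{Tot}
Suppose that three non-zero connected effective divisors on $X$ are pairwise disjoint and numerically proportional. Then they are rational multiples of fibers of a morphism with connected fibers from $X$ onto a smooth curve.
\end{Theorem}

\begin{Theorem}[{\cite{So}, \cite[Theorem 3.1]{BI}}]\label{Som}
Let $Y\subset X$ be a smooth ample divisor with $\dim Y\geq 3$. Then any surjective morphism $Y\rightarrow\PP^1$ extends to $X$.
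\end{Theorem}

\section{On the superrigidity of $\M{n}$}\label{Ssuper}
In this section varieties are smooth and projective, and homomorphisms are homomorphisms of graded $\RR$-algebras. To \textit{rescale} a homomorphism by $c\in\RR^*$ means to multiply it by $c^j$ in degree $j$.

A class with square zero need not be nef up to sign, as the Hirzebruch surface $\mathbb{F}_2$ shows. The following criterion is the source of all the positivity in our argument.

\begin{Lemma}\label{nef}
Let $Y$ be a $3$-fold, and let $x\in N^1(Y)$ satisfy $x^2=0$ in $N^2(Y)$ and $xA^2>0$ for some ample class $A$. If there are linearly independent movable classes $\beta,\beta'$ with $x\beta=x\beta'=0$, then $x$ is nef.
\end{Lemma}
\begin{proof}
We omit pull-backs to smooth birational models from the notation. Let $N$ be an ample class on such a model. Since $x$ is a non-zero isotropic vector of $q_N$ we have $xN^2\neq 0$. The ample cone is connected and has $A$ in its closure, so $xN^2>0$. Hence the hypotheses hold on every model.

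Assume that $x$ is negative on a curve. After blowing-up we may suppose that a prime divisor $E$ maps onto that curve. Let $A$ now be ample on this model, which we call $Y$. Then $xEA<0$. So for small $s>0$ the class $y=x-sE$ satisfies
$$yA^2>0,\qquad \lambda:=y^2A=-2s\,xEA+s^2E^2A>0.$$
Let $N$ be ample on any model over $Y$. The first inequality in (\ref{KT}) for $q_A$, and the second one for $q_N$, give
$$\sqrt{\lambda\, N^2A}\leq NyA\leq NxA\leq \frac{2(N^2x)(N^2A)}{N^3}.$$
By continuity, for every nef class $N$ on every model we get
\begin{equation}\label{ineq}
N^2x\geq 0,\qquad 4(N^2x)^2(N^2A)\geq\lambda\,(N^3)^2.
\end{equation}

Set $v(t)=\vol(A+tx)$ for $t\geq 0$. Suppose that $v(t)>0$, and let $\gamma=\langle(A+tx)^2\rangle$. By Theorem \ref{BFJ} we have $v'(t)=3\gamma x$, and by homogeneity $\gamma(A+tx)=v(t)$. Passing to the limit in (\ref{ineq}) we find $\gamma x\geq 0$, hence $\gamma A\leq v(t)$, and then $4(\gamma x)^2\geq\lambda v(t)$. Thus $(\sqrt{v})'\geq\frac34\sqrt{\lambda}$ wherever $v>0$. Since $v$ is continuous and $v(0)>0$ we conclude that
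$$v(t)\geq\tfrac{9}{16}\lambda t^2\qquad\text{for all } t\geq 0.$$

Now, choose $D\in N^1(Y)$ with $\beta D=-\beta A$ and $\beta'D=\beta'A$. For any $t$ neither of the classes $A+tx\pm D$ is big. Write $D=A_1-A_2$ with $A_1,A_2$ ample. For $t>0$ take a nef class $N$ on a model such that $A+tx-N$ is pseudo-effective and $N^3\geq\lambda t^2/2$. If $N^2D\geq 0$ then
\begin{align*}
(N+A_1)^3-3(N+A_1)^2A_2&\geq N^3+3N^2D-6NA_1A_2-3A_1^2A_2\\
&\geq \lambda t^2/2-6(A+tx)A_1A_2-3A_1^2A_2,
\end{align*}
which is positive for large $t$. By Siu's criterion $N+D$ is big, and so is $A+tx+D$. If $N^2D\leq 0$, the same argument with $A_1$ and $A_2$ exchanged shows that $A+tx-D$ is big. In both cases we have a contradiction.
\end{proof}

The next lemma turns relations in cohomology into divisors. It is a special case of the description of the kernel of a Lefschetz operator due to J. Hu and J. Xiao \cite{HX1}. We include the short proof.

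\begin{Lemma}\label{HL}
Let $L$ be a nef and big class on a $3$-fold $Y$, and let $\alpha\in N^1(Y)$ satisfy $L\alpha=0$ in $N^2(Y)$. Then $\alpha$ is a real linear combination of prime divisors $E$ such that $LE=0$ in $N^2(Y)$.
\end{Lemma}
\begin{proof}
Write $L=A+\sum c_iE_i$ with $A$ ample, $E_i$ prime and $c_i>0$. Let $W\subset N^1(Y)$ be the span of the prime divisors with $LE=0$. Both $W$ and $\alpha$ lie in the $q_A$-orthogonal of $L$, which is negative definite. So we may assume that $\alpha$ is $q_A$-orthogonal to $W$, and we have to show that $\alpha=0$.

By the Hodge index theorem on $E_i$ we have $\alpha^2E_i\leq 0$. Indeed, if $LE_i=0$ then $\alpha_{|E_i}$ is orthogonal to $A_{|E_i}$, and otherwise it is orthogonal to the non-zero nef class $L_{|E_i}$. Therefore $0=\alpha^2L\leq\alpha^2A$, and $\alpha=0$.
\end{proof}

For $n\geq 6$ the classes $x_S$ do not span $H^2(\M{n},\RR)$. Nevertheless, they are enough to recognize a pull-back.

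\begin{Lemma}\label{compare}
Let $n\geq 6$, and let $f:X\rightarrow\M{n}$ be a morphism such that $\pi_T\circ f$ is surjective whenever $|T|=6$. If $\phi:R_n\rightarrow N^*(X)$ is a homomorphism with $\phi(x_S)=f^*x_S$ for all $S$, then $\phi=f^*$.
\end{Lemma}
\begin{proof}
We argue by induction on $n$. The two homomorphisms agree on the classes pulled back by forgetting one marking: for $n=6$ because the $x_S$ generate $R_5$, and for $n>6$ by induction. So they agree on $D_I+D_{I\cup\{j\}}$ for $j\notin I$ and $2\leq|I|\leq n-3$. Hence there is a single class $\eta\in N^1(X)$ such that
$$\phi(D_I)=f^*D_I+(-1)^{|I|}\eta\qquad\text{for all } I.$$

Set $y_I=(-1)^{|I|}f^*D_I$. If $I$ and $J$ split some $S$ in different ways, then $y_Iy_J=0$ and $(y_I+\eta)(y_J+\eta)=0$, so $\eta(y_I+y_J)=-\eta^2$. Any $I$ is one of three sets splitting some $S$ in three different ways. Therefore $\eta y_I=-\eta^2/2$ for all $I$. The signs $(-1)^{|I|}$ of the terms in (\ref{keel}) add up to zero, so $\eta f^*x_S=0$ for all $S$.

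Let $Y\subset X$ be a general complete intersection $3$-fold of very ample divisors. The class $L=\sum_Sf^*x_S$ is nef and big on $Y$. By Lemma \ref{HL}, $\eta_{|Y}$ is a combination of divisors contracted to points by $f$. So on $Y$ we have $\eta y_I=0$, and then $\eta^2=0=\eta L$. The Hodge index theorem yields $\eta_{|Y}=0$. Since $N^1(X)\rightarrow N^1(Y)$ is injective, $\eta=0$.
\end{proof}

\begin{Lemma}\label{unique}
Let $f,g:X\rightarrow\M{5}$ be surjective morphisms with $g^*=cf^*$ on $N^1(\M{5})$ for some $c\in\RR^*$. Then $c=1$ and $f=g$.
\end{Lemma}
\begin{proof}
Let $D$ be a boundary curve, and $h$ a nef and big class with $hD=0$. Let $A$ be ample on $X$. All the components of $f^*D$ and $g^*D$ lie in the $q_A$-orthogonal of $f^*h$, which is negative definite. Write the numerically trivial divisor $g^*D-cf^*D$ as $G^+-G^-$, with $G^{\pm}$ effective and without common components. Then $q_A(G^+,G^+)=q_A(G^+,G^-)\geq 0$, so $G^+=G^-=0$.

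Let $u$ be a cross-ratio, $s=f^*u$ and $t=g^*u$. We have shown that the divisors of $t$ and $t-1$ are $c$ times those of $s$ and $s-1$. Hence $dt/t=c\,ds/s$ and $dt/(t-1)=c\,ds/(s-1)$. Taking the quotient we get $s=t$, and then $c=1$.
\end{proof}

Now, we treat the basic case of six markings.

\begin{Proposition}\label{six}
Let $Y$ be a $3$-fold, and $\phi:R_6\rightarrow N^*(Y)$ a homomorphism which is non-zero in degree three. Then $\phi$ is a rescaling of $f^*$ for a surjective morphism $f:Y\rightarrow\M{6}$.
\end{Proposition}
\begin{proof}
By Poincar\'e duality $\phi$ is injective. Set $\xi_S=\phi(x_S)$ and $\beta_P=\phi(x_P)$, and fix an ample divisor $A$.

\smallskip
\textit{Step 1: nefness.} Let $S_1,\dots,S_4\subset P$ be distinct, $a=\xi_{S_1}-\xi_{S_2}$ and $b=\xi_{S_3}-\xi_{S_4}$. Then $a^2=b^2=-2\beta_P$ and $ab=0$. By the Hodge index theorem on a prime divisor $E$ we cannot have $\beta_PE<0$. So $\beta_P$ is movable.

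The $\xi_S$ are non-zero isotropic vectors of $q_A$, so $\xi_SA^2\neq 0$. If $S\cup S'=P$ then $q_A(\xi_S,\xi_{S'})=\beta_PA>0$. By (\ref{KT}) all the numbers $\xi_SA^2$ have the same sign. After rescaling by $-1$ if necessary, they are positive.

Each $S$ lies in two sets $P,P'$. The classes $\beta_P,\beta_{P'}$ are linearly independent and vanish on $\xi_S$. By Lemma \ref{nef} every $\xi_S$ is nef.

\smallskip
\textit{Step 2: boundary divisors.} Let $L_I$ be the sum of the $x_S$ such that $I$ splits $S$. Then $L_ID_I=0$. The identities
$$x_{1234}x_{1235}x_{1236}=[pt]=x_{1245}x_{1345}x_{1246}$$
show that the nef classes $L_I$ and $\phi(L_I)$ are big. By Lemma \ref{HL}, $\phi(D_I)$ is the class of an $\RR$-divisor $\Gamma_I$ whose components $E$ satisfy $\phi(L_I)E=0$. Since the $\xi_S$ are nef, this means that $\xi_SE=0$ for every $S$ split by $I$.

We claim that each $\Gamma_{ij}$ has a component $E_{ij}$ which appears in no $\Gamma_J$ with $D_J\neq D_{ij}$. A component $E$ of $\Gamma_{ij}$ determines a class $e\in H^2(\M{6},\RR)$ by the rule $ey=E\phi(y)$ for $y\in H^4(\M{6},\RR)$. As $\phi$ is injective we can choose $E=E_{ij}$ with $e\neq 0$. Then $eL_{ij}=0$.

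The only prime divisor of $\M{6}$ on which all the $\pi_S$ with $i,j\in S$ are constant is $D_{ij}$. Indeed, these maps separate the points of $M_{0,6}$, and no other boundary divisor splits all these sets $S$. By Lemma \ref{HL} on $\M{6}$, $e$ is a multiple of $D_{ij}$. If $E_{ij}$ appears in $\Gamma_J$, then $ex_S=0$ for every $S$ split by $J$. So all such $S$ contain $i$ and $j$, which forces $D_J=D_{ij}$.

\smallskip
\textit{Step 3: fibrations.} Fix $S$, say $S=\{1,2,3,4\}$. Replacing $D_I$ by $\Gamma_I$ in the three expressions (\ref{keel}) we get $\RR$-divisors $G_2,G_3,G_4$ of class $\xi_S$, where $G_j$ is the sum over the splittings pairing $1$ with $j$. The divisor $E_{1j}$ appears in $G_j$ and not in the other two.

All the components of the $G_j$ lie in the $q_A$-orthogonal of $\xi_S$, on which $q_A$ is negative semi-definite with kernel $\RR\xi_S$. Write $G_j=G^+-G^-$ with $G^\pm$ effective and without common components. In
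$$0=q_A(G^+,G^+)+q_A(G^-,G^-)-2q_A(G^+,G^-)$$
the three terms are non-positive, so they vanish. Hence each connected component $\Phi$ of $G^+$ or $G^-$ is isotropic, and its class is a positive multiple of $\xi_S$. By Zariski's lemma $\Phi$ spans the kernel of the intersection matrix of its components, so it is a real multiple of an integral divisor.

A prime divisor orthogonal to $\xi_S$ is either a component of $\Phi$ or disjoint from it. Therefore any two of the divisors $\Phi$ have equal or disjoint supports, and those containing $E_{12}$, $E_{13}$ and $E_{14}$ are pairwise disjoint. By Theorem \ref{Tot} there is a morphism $g_S:Y\rightarrow C_S$ onto a curve, with connected fibers whose class is a positive multiple of $\xi_S$. By Zariski's lemma again, each $G_j$ is the pull-back of an $\RR$-divisor on $C_S$.

\smallskip
\textit{Step 4: logarithmic forms.} We use the construction in \cite{To}, \cite{Pe}. Let $G=\sum a_iE_i$ be a numerically trivial $\RR$-divisor. By the $\partial\overline{\partial}$-lemma there is a real function $h$, unique up to a constant, which locally differs from $\sum a_i\log|s_i|^2$ by a pluriharmonic function, where $s_i$ is an equation of $E_i$. Then $\omega(G)=\partial h$ is a closed rational $1$-form with residue $G$. It is linear in $G$ and compatible with pull-backs.

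For a unit $u$ on $M_{0,6}$ set
$$\omega_u=\omega\Big(\sum_{D_I}\ord_{D_I}(u)\,\Gamma_I\Big),$$
so that $\omega_{uv}=\omega_u+\omega_v$. If $u$ is a cross-ratio of $S$, then by Step 3 the forms $\omega_u$ and $\omega_{u-1}$ are pulled back from $C_S$ and linearly independent over $\CC$. In particular
\begin{equation}\label{wedge}
\omega_u\wedge\omega_{u-1}=0.
\end{equation}

Write the points of $M_{0,6}$ as $(0,1,\infty,z_4,z_5,z_6)$, and set $C_i=C_{123i}$. The subfields $\CC(C_4)$, $\CC(C_5)$, $\CC(C_6)$ of $\CC(Y)$ are algebraically independent because $\xi_{1234}\xi_{1235}\xi_{1236}\neq 0$. Define a non-constant function $t_i\in\CC(C_i)$, a form $\sigma_i$, and $\lambda_i\in\CC(C_i)^*$ by
$$t_i\,\omega_{z_i}=(t_i-1)\,\omega_{z_i-1}=\sigma_i=\lambda_i\,dt_i.$$
For $i\neq j$ apply (\ref{wedge}) to the cross-ratios $z_j/z_i$ and $(z_j-1)/(z_i-1)$. We find that $\theta=\omega_{z_i-z_j}$ satisfies
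$$\Big(\frac{\sigma_j}{t_j-\epsilon}-\frac{\sigma_i}{t_i-\epsilon}\Big)\wedge\Big(\theta-\frac{\sigma_i}{t_i-\epsilon}\Big)=0\qquad\text{for }\epsilon=0,1.$$
Since $t_i\neq t_j$ and $\sigma_i\wedge\sigma_j\neq 0$, the two left factors are linearly independent over $\CC(Y)$. So these equations have at most one solution, and a direct check shows that it is
$$\omega_{z_i-z_j}=\frac{\sigma_i-\sigma_j}{t_i-t_j}.$$
This form is closed, and so are $\sigma_i$ and $\sigma_j$. Hence
$$0=(dt_i-dt_j)\wedge(\sigma_i-\sigma_j)=(\lambda_i-\lambda_j)\,dt_i\wedge dt_j.$$
Therefore $\lambda_4=\lambda_5=\lambda_6$, and by algebraic independence this function is a constant $\lambda\neq 0$.

\smallskip
\textit{Step 5: the morphism.} Consider the dominant rational map $f=(t_4,t_5,t_6):Y\dashrightarrow M_{0,6}$. The units on $M_{0,6}$ are generated by the constants and by $z_i$, $z_i-1$, $z_i-z_j$. So $\omega_u=\lambda\,d\log f^*u$ for every unit $u$.

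If $u$ is a cross-ratio of $S$, it follows that $f^*u$ is constant along the general fibers of $g_S$, that is $f^*u\in\CC(C_S)$. Hence every $\pi_S\circ f$ is a morphism, and so is $f:Y\rightarrow\M{6}$. Moreover $\xi_S=c_Sf^*x_S$ with $c_S>0$. For distinct $S,S'\subset P$ we have $\beta_P=c_Sc_{S'}f^*x_P$, so all the $c_S$ are equal. We conclude by rescaling $\phi$ and applying Lemma \ref{compare}.
\end{proof}

\begin{Definition}
A homomorphism $\phi:R_n\rightarrow N^*(X)$ is \textit{non-degenerate} if $\phi(x_T)\neq 0$ for every set $T$ of six markings.
\end{Definition}

We can now prove the main result of this section.

\begin{Theorem}\label{super}
Let $X$ be a smooth projective variety, $n\geq 6$, and $\phi:R_n\rightarrow N^*(X)$ a non-degenerate homomorphism. Then there are a unique morphism $f:X\rightarrow\M{n}$ and a unique $c\in\RR^*$ such that $\phi$ is the rescaling of $f^*$ by $c$.
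\end{Theorem}
\begin{proof}
For any such $f$ the morphisms $\pi_P\circ f$ are surjective. So uniqueness follows from Lemma \ref{unique}.

Assume first that $n=6$. By Proposition \ref{six} we may suppose that $m=\dim X\geq 4$. There is a subvariety $W$ of dimension three with $\phi([pt])W\neq 0$. Let $\mu:X'\rightarrow X$ be a smooth birational model with a prime divisor $E$ mapping onto $W$. Then $\mu^*\phi([pt])EA^{m-4}\neq 0$ for $A$ ample. So the polynomial $A\mapsto\mu^*\phi([pt])A^{m-3}$ is not identically zero, and it is non-zero at some very ample $A$.

Let $Y\subset X'$ be the intersection of $m-3$ general members of $|A|$. Proposition \ref{six} gives a surjective morphism $f_Y:Y\rightarrow\M{6}$ and a constant $c$. Applying Theorem \ref{Som} repeatedly we extend $\pi_S\circ f_Y$ to $t_S:X'\rightarrow\M{S}$. We have $c\,t_S^*[pt]=\mu^*\phi(x_S)$ because this holds on $Y$. So $t_S$ contracts the fibers of $\mu$ and descends to $X$.

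The image of $f=(t_S):X\rightarrow\prod_S\M{S}$ is irreducible and contains $\M{6}$. It has dimension at most three since $\phi(\sum x_S)^4=0$. So it is equal to $\M{6}$, and we conclude by Lemma \ref{compare}.

Now let $n>6$. For each set $T$ of six markings we get $f_T:X\rightarrow\M{T}$ and $c_T$. If $T\cap T'=P$, then Lemma \ref{unique} shows that $c_T=c_{T'}$ and that $f_T,f_{T'}$ induce the same morphism to $\M{P}$. Hence $c_T=c$ does not depend on $T$, and for each $S$ the morphism $t_S:X\rightarrow\M{S}$ induced by $f_T$ does not depend on $T\supset S$.

Let $p\in X$ be general, and let $z\in M_{0,n}$ be the point with $\pi_{123j}(z)=t_{123j}(p)$ for all $j\geq 4$. Then $\pi_T(z)=f_T(p)$ if $T\supset\{1,2,3\}$. So $\pi_S(z)=t_S(p)$ whenever $1\in S$. The same holds if $1\notin S$, because a point of $M_{0,S\cup\{1\}}$ is determined by the cross-ratios involving the marking $1$. Thus $f=(t_S)$ maps $X$ to $\M{n}$, and Lemma \ref{compare} applies again.
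\end{proof}

\section{K\"ahler manifolds with the cohomology of $\M{n}$}\label{Sstrong}
Throughout this section $n\geq 6$ and $M=\M{n}$. We first show that a K\"ahler manifold with the cohomology ring of $M$ is a finite cover of $M$.

\begin{Proposition}\label{cover}
Let $X$ be a compact K\"ahler manifold, and $\phi:H^*(M,\RR)\rightarrow H^*(X,\RR)$ an isomorphism of graded algebras. Then $X$ is projective, $\chi(\mathcal{O}_X)=1$, and $\phi$ is a rescaling of $f^*$ for a finite surjective morphism $f:X\rightarrow M$.
\end{Proposition}
\begin{proof}
Let $z\in U(1)$ act on $H^{p,q}(X)$ by $z^{p-q}$. Via $\phi$ this gives an action of $U(1)$ on the algebra $R_n=N^*(M)$. By Theorem \ref{super} each element acts on $H^2(M,\RR)$ as a scalar multiple of an integral matrix. So the image of $U(1)$ in $PGL(H^2(M,\RR))$ is countable and connected, hence trivial. Since a K\"ahler class is fixed, the action is trivial and $H^{2,0}(X)=0$.

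Therefore $X$ is projective, and its cohomology is generated by divisors. In particular $\chi(\mathcal{O}_X)=1$ and $H^{2*}(X,\RR)=N^*(X)$. Theorem \ref{super} provides $f$. It contracts no curve because $f^*$ is surjective on $N^1$, and $\dim X=\dim M$.
\end{proof}

Suppose that $\phi$ comes from an isomorphism of the integral cohomology rings. Then $f^*=k\phi$ on $H^2$ for a non-zero integer $k$. After rescaling $\phi$ by $-1$ if necessary, we are in the following situation.

\begin{Definition}
A \textit{model of $M$ of index $k\geq 1$} is a smooth projective variety $X$, with a finite surjective morphism $f:X\rightarrow M$ and a graded ring isomorphism $\phi:H^*(M,\ZZ)\rightarrow H^*(X,\ZZ)$, such that $f^*=k^j\phi$ on $H^{2j}$.
\end{Definition}

For a model, $\phi$ preserves intersection numbers and $\deg f=k^d$. So $f$ is an isomorphism if and only if $k=1$. \textit{From now on we identify the cohomology rings of $X$ and $M$ by $\phi$.} This identifies the nef cones, and hence the cones of curves. We denote by $K$ the class of $K_X$. We have
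\begin{equation}\label{parity}
K\equiv K_0 \pmod 2.
\end{equation}
Indeed, the cohomology is generated in degree two, so $\phi$ commutes with $Sq^2$ and preserves the second Wu class.

Let $\mathcal{R}$ be the ramification divisor of $f$, and $\Theta=k^{-d}f_*\mathcal{R}$. This is an effective $\QQ$-divisor on $M$, and by the Hurwitz formula its class is
\begin{equation}\label{theta}
\Theta=\tfrac{1}{k}K-K_0.
\end{equation}

\begin{Lemma}\label{rays}
Let $X$ be a model of index $k$. The $K$-negative extremal rays of its cone of curves are spanned by the classes $F_I$ with $|I|=3$ and $KF_I<0$. For such an $I$ the following hold:
\begin{itemize}
\item[-] $KF_I=-1$, and $f^*D_I=kE$ as divisors, where $E$ is a prime divisor of class $D_I$;
\item[-] $E$ is the exceptional divisor of the blow-up of a smooth projective variety along a smooth subvariety $Z$ of codimension two;
\item[-] $f$ maps the fibers of $\tau:E\rightarrow Z$ onto fibers of $D_I\rightarrow\M{n-2}$, and $c_1(T_{E/Z})^2=0$ in $H^4(E,\QQ)$.
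\end{itemize}
\end{Lemma}
\begin{proof}
Consider a $K$-negative extremal ray, and choose $S$ such that $x_S$ is positive on it. Then $\pi_S\circ f$ is finite on the fibers of the contraction of the ray, so these have dimension at most one. By \cite{An} and \cite[Theorem 1.2]{Wi} such a contraction of a smooth variety is either a conic bundle, or the blow-up of a smooth variety along a smooth center of codimension two.

In the first case $v^d=0$ for all $v$ in a hyperplane of $N^1(X)$. This is impossible, since
$$(aD_{12}+bD_{13}+cD_{14})^d=(-1)^{d-1}(a^d+b^d+c^d)$$
does not vanish on any plane. So we have an exceptional divisor $\tau:E\rightarrow Z$, with fiber $\ell$ satisfying $K\ell=E\ell=-1$.

Set $\zeta=c_1(T_{E/Z})$. The ring $H^*(E,\QQ)$ is free over $H^*(Z,\QQ)$ with basis $1,\zeta$, and $\zeta^2\in H^4(Z,\QQ)$. So a class in $H^2(E,\QQ)$ with square zero is either a multiple of $\zeta$ or pulled back from $Z$. In particular $x_{S|E}$ is a non-zero multiple of $\zeta$, and $\zeta^2=0$.

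We claim that $x_{P|E}=0$ for every $P\supset S$. This is clear if some other $x_{S'}$ with $S'\subset P$ restricts to a multiple of $\zeta$. Otherwise the other four classes are pulled back from $Z$. Then the restriction of $x_P=x_{S'}x_{S''}=x_Sx_{S'}$ lies in $H^*(Z,\QQ)\cap\zeta H^*(Z,\QQ)=0$.

Thus $f(E)$ dominates $\M{S}$, but does not dominate $\M{P}$ for any $P\supset S$. If $f(E)$ met $M_{0,n}$, all the cross-ratios on it would be algebraic over one of them, contradicting $\dim f(E)\geq 2$. So $f(E)=D_I$, where we may assume $|I\cap S|\geq 3$. If $|I|\geq 4$, then $D_I$ would dominate $\M{P}$ for a set $P\supset S$ with $|P\cap I|\geq 4$. Therefore $|I|=3$.

If $|S'\cap I|\leq 1$ then $x_Sx_{S'}D_I\neq 0$. So $x_{S'|E}$ is not a multiple of $\zeta$, and $x_{S'}\ell=0$. This shows that $f(\ell)$ is a fiber of $D_I\rightarrow\M{n-2}$.

In our identification $f_*$ is multiplication by a positive scalar in each degree. Hence the classes of $E$ and $\ell$ are $aD_I$ and $bF_I$ with $a,b>0$. The numbers $a=-EF_I$ and $b=-D_I\ell$ are integers, and $ab=-E\ell=1$. So $a=b=1$. Any component of $f^{-1}(D_I)$ has class a positive multiple of $D_I$. So it is negative on $\ell$, and must be $E$. This gives $f^*D_I=kE$.

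Finally, $K_0$ is not nef. By the above for $X=M$, some $F_I$ spans an extremal ray, and by symmetry all of them do.
\end{proof}

\begin{Theorem}\label{chern}
Let $X$ be a compact K\"ahler manifold and $n\geq 6$. If there is an isomorphism of graded rings $H^*(\M{n},\ZZ)\cong H^*(X,\ZZ)$ preserving $c_1$, then $X\cong\M{n}$.
\end{Theorem}
\begin{proof}
By Proposition \ref{cover}, $X$ is a model of some index $k$ with $K=\pm K_0$. We show that $k=1$.

Suppose that $K=-K_0$. Then $KF_I=1$ for all triples $I$, so $K$ is nef by Lemma \ref{rays}. For $n\geq 7$ there are F-curves with $K_0F>0$, hence $n=6$. But a smooth $3$-fold with nef canonical class has $\chi(\mathcal{O}_X)=-K_Xc_2(X)/24\leq 0$ by \cite{Mi}, a contradiction.

Therefore $K=K_0$. By Lemma \ref{rays}, $f$ has ramification index $k$ over every $D_I$ with $|I|=3$. So $\Theta-(1-\frac1k)B_3$ is effective. By (\ref{theta}) its class is $(1-\frac1k)(-K_0-B_3)$. By (\ref{can}) the coefficient of $B_3$ in $-K_0-B_3$ is $\frac{8-2n}{n-1}<0$. Theorem \ref{KM} forces $k=1$.
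\end{proof}

A deformation equivalence, or a symplectomorphism for some choice of K\"ahler forms, gives a diffeomorphism preserving the Chern classes. So the last assertion of Theorem \ref{thm1} follows.

\begin{Remark}\label{sharp}
The surface $\M{5}$ degenerates to the blow-up of $\PP^2$ at four points, three of which are collinear. Likewise, the Hassett space with weights $(1,\frac13,\frac13,\frac13,\frac13,\frac13)$ considered in \cite{FM2} is the blow-up of $\PP^3$ at five general points. It degenerates to a blow-up at five points in special position. Both varieties are infinitesimally rigid. Theorem \ref{super} also fails for $n=5$, since every isometry of $H^2(\M{5},\RR)$ defines an automorphism of $R_5$.
\end{Remark}

\subsection{Pontryagin classes and the Segre cubic}
A homeomorphism need not preserve $c_1$, but by Novikov's theorem \cite{No} it preserves the rational Pontryagin classes. We call a model \textit{topological} if $\phi$ preserves these classes. Note that this condition is not affected by rescaling by $-1$.

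Let $X$ be a topological model with $n$ even. By (\ref{parity}) there is a line bundle $L$ on $M$ of class $(K+K_0)/2$. The Todd class is $e^{c_1/2}\widehat{A}$, and $\widehat{A}$ depends only on the Pontryagin classes. Since $d$ is odd, Riemann--Roch gives, as in \cite{HK},
\begin{equation}\label{RR}
\chi(M,L)=\int_Me^{K/2}\widehat{A}(M)=\chi(X,K_X)=-\chi(\mathcal{O}_X)=-1.
\end{equation}
We will play this against the Kawamata--Viehweg vanishing theorem on $M$. We begin with six markings.

\begin{Proposition}\label{segre}
A topological model of $\M{6}$ has index one.
\end{Proposition}
\begin{proof}
Consider the integral class $B=(K-K_0)/2$. By Theorem \ref{KM}, $-K_0$ is nef and big. So $B$ is non-negative on the part of the cone of curves where $K\geq 0$. By Lemma \ref{rays} it vanishes on the $K$-negative rays. Hence $B$ is nef. Since $L=K_0+B$, equation (\ref{RR}) and Kawamata--Viehweg vanishing show that $B$ is not big. If $B=0$ then $k=1$ by the proof of Theorem \ref{chern}. Assume that $B\neq 0$.

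The ten divisors $D_J$ with $|J|=3$ are pairwise disjoint quadrics, with rulings $F_J,F_{J^c}$. Let $\mathcal{Q}$ be the set of those on which $B$ is numerically trivial. We claim that
\begin{equation}\label{both}
BF_J=0\ \Longrightarrow\ D_J\in\mathcal{Q}.
\end{equation}
Indeed, if $BF_J=0$ then Lemma \ref{rays} gives a ruled surface $E\rightarrow Z$ of class $D_J$. The curve $Z$ is rational since $H^3(X,\QQ)=0$. So $8=K_E^2=(K+D_J)^2D_J=-4(KF_{J^c}-1)$, and $BF_{J^c}=0$.

Set $\gamma=B^2$ if $B^2\neq 0$, and $\gamma=BA$ with $A$ ample otherwise. This is a non-zero movable class in the cone of curves. It vanishes on $B$ and on the divisors in $\mathcal{Q}$. So $K'=K-\sum_{D\in\mathcal{Q}}D$ satisfies $K'\gamma=K_0\gamma<0$. By Theorem \ref{KM} there is an F-curve $F$ with $K'F<0$.

By (\ref{both}) we have $K'F_J\geq 0$ for all triples $J$. So the parts of $F$ have the form $\{a,b\}$, $\{c\}$, $\{p,q\}$, $\{r\}$. Then $KF=2BF$, and the only quadrics meeting $F$ are $D_{abc}$ and $D_{abr}$, each with intersection number one. Hence $BF=0$, and we may assume that $D_{abr}\in\mathcal{Q}$.

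Set $I=\{a,b,c\}$. For $i\in I$ and $j\in I^c$ let $F^{ij}$ be the F-curve with parts $I\setminus\{i\}$, $\{i\}$, $I^c\setminus\{j\}$, $\{j\}$, and let $J_{ij}=(I\setminus\{i\})\cup\{j\}$. Call $(i,j)$ good if $BF^{ij}=0$ and $D_{J_{ij}}\in\mathcal{Q}$. We have just seen that $(c,r)$ is good.

The class $F^{ij}+F_{J_{ij}}$ does not depend on $i$: it is the fiber class of the map forgetting $j$ on $D_{I^c\setminus\{j\}}\cong\M{5}$. Symmetrically, $F^{ij}+F_{J_{ij}^c}$ does not depend on $j$. Since $B$ is nef, (\ref{both}) shows that all nine pairs are good.

Let $H=(B_3-K_0)/2$. This is the pull-back of the hyperplane class of the Segre cubic, whose nodes are the images of the ten quadrics \cite[Section 3]{FM2}. So $H^3=3$ and $HD_J=0$ for $|J|=3$. Since $D_I^3=2$ we get $(H-D_I)^3=1$. The class
$$B'=B-(BF_I)(H-D_I)$$
vanishes on the nine curves $F^{ij}$, and on $F_J$ for every triple $J\neq I^c$.

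On a quintic del Pezzo surface $D_{uv}$, the four classes $F_J$ with $u,v\notin J$ are those of four disjoint lines. Together with any fifth line they span $H_2(D_{uv},\RR)$. If $u,v\in I^c$ we may take some $F^{ij}$ as fifth line, so $B'$ is trivial on $D_{uv}$. If $u\in I$ and $v\in I^c$ we may then take $D_{uv}\cap D_{I^c\setminus\{v\}}$, and again $B'$ is trivial on $D_{uv}$. Thus $B'$ vanishes on all F-curves except possibly those of class $F_{I^c}$. This class lies in the span of the other nine lines of $D_{ab}$. Therefore $B'=0$.

So $B$ is a positive multiple of $H-D_I$, and $B^3>0$. This contradicts the fact that $B$ is not big.
\end{proof}

Next, we show that a topological model of index $k\geq 2$ cannot have nef canonical class. We need two lemmas.

\begin{Lemma}\label{big}
Let $X$ be a model of $\M{n}$ with $n$ even. If $K$ is nef then it is big.
\end{Lemma}
\begin{proof}
First we show that $N^{d-1}\neq 0$ for every integral class $N\equiv K_0\pmod 2$. Let $|I|=3$. On $D_I=\PP^1\times\M{n-2}$ the class $N$ has odd degree $a$ on the first factor. By (\ref{can}) its restriction $N'$ to the second factor is congruent to $\sum_{i\notin I}\psi_i$. Therefore
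$$(N')^{d-2}\equiv\sum\binom{d-2}{a_1,\dots,a_{n-3}}^2\equiv(n-3)^{d-2}\equiv 1\pmod 2,$$
and $N^{d-1}D_I=(d-1)\,a\,(N')^{d-2}\neq 0$.

Now assume that $K^d=0$, and consider the non-zero movable class $\gamma=K^{d-1}$. The numbers $KF_I$ are odd and non-negative. By the cone theorem and Lemma \ref{rays} for $M$ itself, $N_t=K+tK_0$ is nef for $0\leq t\leq 1$. This gives $K_0\gamma\geq 0$, while (\ref{theta}) gives $K_0\gamma\leq 0$. Hence $N_t\gamma=0$.

Suppose that $N_t^{d-1}D>0$, and write $D=A_1-A_2$ with $A_1,A_2$ ample. Siu's criterion for $N_t+sA_1$ and $sA_2$ shows that $N_t+sD$ is big for small $s>0$. So $\gamma D>0$. It follows that $N_t^{d-1}\in\RR\gamma$ for all $t\in[0,1]$.

Taking the leading coefficient in $t$ we see that $\gamma$ is proportional to $K_0^{d-1}\neq 0$. Therefore $\gamma$ is $S_n$-invariant. Then it vanishes on the non-zero invariant nef class $\sum_{\sigma\in S_n}\sigma^*K$, which is big by Theorem \ref{KM}. This is a contradiction.
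\end{proof}

\begin{Lemma}\label{klt}
For any model the pair $(M,\Theta)$ is Kawamata log terminal.
\end{Lemma}
\begin{proof}
Set $e=\deg f$. Any point of $M$ has a coordinate neighborhood $U$ such that $f^{-1}(U)$ is a disjoint union of relatively compact open subsets of coordinate charts. Let $J$ be the Jacobian determinant of $f$ in these coordinates. Its norm $\nu$ is an equation of $f_*\mathcal{R}=e\Theta$ on $U$. For $y\in U$ outside the branch locus, the inequality between the geometric and the arithmetic mean gives
$$|\nu(y)|^{-2/e}\leq\frac1e\sum_{f(x)=y}|J(x)|^{-2}.$$
The integral of the sum over $U$ is the Euclidean volume of $f^{-1}(U)$, which is finite. So $|\nu|^{-2/e}$ is locally integrable, as required.
\end{proof}

Finally, we obtain part (ii) of Theorem \ref{thm1} in the following form.

\begin{Theorem}\label{pont}
Let $X$ be a compact K\"ahler manifold, and let $n\geq 6$ be even. If there is an isomorphism of graded rings $H^*(\M{n},\ZZ)\cong H^*(X,\ZZ)$ preserving the rational Pontryagin classes, then $X\cong\M{n}$. In particular, this holds if $X$ is homeomorphic to $\M{n}$.
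\end{Theorem}
\begin{proof}
By Proposition \ref{cover} it is enough to show that every topological model has index one. We argue by induction on $n$, starting from Proposition \ref{segre}. Let $n\geq 8$, and suppose that $k\geq 2$.

If $K$ is nef then it is big by Lemma \ref{big}. By (\ref{theta}) we have
$$L-K_0=\frac12\,\Theta+\frac{k-1}{2k}\,K.$$
By Lemma \ref{klt} and Kawamata--Viehweg vanishing, $H^i(M,L)=0$ for $i>0$. This contradicts (\ref{RR}).

So $K$ is not nef. Let $I$ and $\tau:E\rightarrow Z$ be as in Lemma \ref{rays}, let $\iota:E\rightarrow X$ be the inclusion, and write $D_I=\PP^1\times M'$ with $M'=\M{n-2}$. The finite morphism $f_{|E}$ induces a finite surjective morphism $f':Z\rightarrow M'$. We show that $Z$ is a topological model of $M'$ of the same index $k$.

By the blow-up formula $H^*(Z,\ZZ)$ is, up to a shift, a direct summand of $H^*(X,\ZZ)$. So $Z$ and $E$ have torsion free cohomology. Since $k^j\iota^*\phi=\iota^*f^*$ on $H^{2j}$, the map $\iota^*\phi$ factors through the surjection $H^*(M,\ZZ)\rightarrow H^*(D_I,\ZZ)$. We get a ring homomorphism
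$$\rho:H^*(D_I,\ZZ)=H^*(M',\ZZ)[x]/(x^2)\rightarrow H^*(E,\ZZ),\qquad k^j\rho=f_{|E}^*\ \text{ on } H^{2j}.$$
As $\tau^*H^*(Z,\ZZ)$ is a direct summand of $H^*(E,\ZZ)$, the restriction of $\rho$ to $H^*(M',\ZZ)$ is $\tau^*\phi'$ for a ring homomorphism $\phi':H^*(M',\ZZ)\rightarrow H^*(Z,\ZZ)$. It satisfies $k^j\phi'=f'^*$, so it is injective.

For $z\in H^*(Z,\ZZ)$ we have $\tau_*\iota^*\iota_*\tau^*z=-z$, because $E$ has degree $-1$ on the fibers of $\tau$. Hence $\tau_*\iota^*$ is surjective, and so is $\tau_*\rho$. The class $\rho(x)$ has degree one on the fibers, so $\tau_*\rho(y+xy')=\phi'(y')$ for $y,y'\in H^*(M',\ZZ)$. Therefore $\phi'$ is surjective.

It remains to compare the total Pontryagin classes. The class of $E$ is $\phi(D_I)$, and $c_1(T_{E/Z})^2=0$. So
$$\tau^*p(Z)=p(E)=\iota^*\phi\big(p(M)(1+D_I^2)^{-1}\big)=\rho(p(D_I))=\tau^*\phi'(p(M')).$$
Thus $Z$ is a topological model of $\M{n-2}$ of index $k\geq 2$, contrary to the induction hypothesis.
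\end{proof}

\begin{Remark}
For odd $n$ the right hand side of (\ref{RR}) is $+1$. If $k\geq 2$ and $K$ is nef and big, the vanishing theorem then gives $h^0(M,L)=1$ instead of a contradiction. We do not know whether Theorem \ref{pont} holds for odd $n$. By Proposition \ref{cover} a counterexample would be a cover of $\M{n}$ of degree $k^{n-3}$ for some $k\geq 2$.
\end{Remark}

\end{document}
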